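\documentclass[11pt,reqno]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}

\title[Runge approximation for special Lagrangians]{Runge approximation and an $h$-principle for special Lagrangian submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that for $m\geq3$ every compact piece of a special Lagrangian in $\C^m$ can be approximated by complete special Lagrangians with finitely many planar ends, and by closed special Lagrangians in a fixed flat torus. Singular points with regular tangent cones are allowed and are preserved to any order. The underlying result is an $h$-principle: every closed Lagrangian immersion with zero Maslov class becomes special after connected sum with finitely many planes. It follows that a closed oriented manifold is the compactification of an immersed special Lagrangian with planar ends exactly when its complexified tangent bundle is trivial. It also follows that the logarithmic singularities of Chen and Lien occur on closed special Lagrangians.
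\end{abstract}

\maketitle

\section{Introduction}

Let $m\geq3$, and let $\iota\colon L\to\C^m$ be an oriented Lagrangian immersion. Its angle $\theta$ is defined by
\[
 \iota^*\Omega=e^{i\theta}\,\mathrm{vol}_L,\qquad \Omega=dz_1\wedge\dots\wedge dz_m .
\]
We call $L$ \emph{graded} if a continuous real-valued branch of $\theta$ has been chosen, and \emph{special} if $\theta=0$. Special Lagrangians minimize volume \cite{HarveyLawson}. The same terms apply in a flat torus.

We consider ends of two kinds. A \emph{vertex} is an end $(0,r_0)\times\Sigma$ on which $\theta=0$ and
\[
 r^{-1}\bigl(\iota(r,y)-x\bigr)\longrightarrow y\qquad(r\to0),
\]
together with all derivatives in $\log r$ and $y$. Here $x\in\C^m$, and $\Sigma$ is a closed connected special Legendrian submanifold of the unit sphere. No rate is imposed. By \cite{Allard,Simon}, this describes a special Lagrangian near any point where some tangent cone has multiplicity one and a smooth connected link. We write $\bar L$ for $L$ with one point added at each vertex.

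A \emph{planar end} is the graph of $d\psi$ over the exterior of a ball in an affine Lagrangian plane, where $\nabla^j\psi=O(r^{2-m-j})$ for all $j$. It is \emph{flat} if $\psi=0$. We say that $L$ has \emph{finite type} if $\bar L$ is the union of a compact set and finitely many planar ends, and that $L$ is \emph{closed} if $\bar L$ is compact. An immersion of finite type without vertices is proper and has finite total curvature $\int|A|^m$.

Chen and Lien \cite{ChenLien} proved that the Harvey--Lawson cones in $\C^8$ and $\C^9$ are obstructed, and constructed vertices that approach them at logarithmic rates. These examples are germs. Local special Lagrangians are abundant, whereas the known global ones come from symmetry, from algebraic geometry, or from gluing pieces that almost solve the equation. This raises a basic question: what does completeness or compactness imply about the local geometry, the singularities and the topology of a special Lagrangian? We show that it implies very little.

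\subsection{Runge approximation}

Let $K\subset\bar L$ be compact and let $\mu>0$. Immersions $\iota_n$ converge to $\iota$ \emph{on $K$ to order $\mu$} if they converge smoothly near $K$ away from the vertices, and
\[
 r^{j-1-\mu}\,\nabla^j(\iota_n-\iota)\longrightarrow0\qquad(j\geq0)
\]
uniformly near each vertex in $K$. In particular $\iota_n$ and $\iota$ then have the same singular points and tangent cones in $K$, and agree there up to $O(r^{1+\mu})$.

\begin{theorem}\label{thm:runge}
Let $\iota\colon P\to\C^m$ be a special Lagrangian immersion with finitely many vertices. Let $K\subset\bar P$ be compact and let $\mu>0$.
\begin{enumerate}
\item[(a)] There are special Lagrangian immersions $\iota_n\colon N_n\to\C^m$ of finite type such that each $\bar N_n$ contains a fixed neighborhood of $K$ and $\iota_n\to\iota$ on $K$ to order $\mu$.
\item[(b)] Let $\Gamma\subset\C$ be a lattice contained in an imaginary quadratic field, and let $X=\C^m/\Gamma^m$. There are closed connected special Lagrangian immersions $\iota_n\colon N_n\to X$ that converge in the same sense to the projection of $\iota$ to $X$.
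\end{enumerate}
In both cases the vertices of $N_n$ are those of $P$, together with a copy of each rotated by $e^{-i\pi/m}$. In particular, $N_n$ is smooth if $P$ is.
\end{theorem}

Additional vertices cannot always be avoided. The links of all the vertices of $N_n$ together bound a compact manifold, and there are special Legendrian links that do not bound \cite{HaskinsPacini}.

\subsection{The $h$-principle}

Theorem~\ref{thm:runge} rests on the following existence theorem, in which the angle may be arbitrarily large.

\begin{theorem}\label{thm:h}
Let $L\to\C^m$ be a closed graded Lagrangian immersion, possibly with vertices. Then the connected sum of $L$ with finitely many copies of $\R^m$ admits a special Lagrangian immersion of finite type. If $\mu>0$ and $K\subset\bar L$ is compact and disjoint from $\supp\theta$, the sums can be formed away from $K$, and the new immersions can be chosen to converge to the given one on $K$ to order $\mu$.
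\end{theorem}

An immersion of finite type without vertices has a natural compactification. We add a point to each planar end and use the inversion of the plane as a chart.

\begin{theorem}\label{thm:topology}
A closed oriented $m$-manifold $M$ is the compactification of a special Lagrangian immersion of finite type in $\C^m$ if and only if $TM\otimes\C$ is trivial.
\end{theorem}

This is the condition of Gromov and Lees for $M$ to admit any Lagrangian immersion in $\C^m$ \cite{Gromov,Lees}. It holds for all stably parallelizable manifolds. Thus every closed orientable $3$-manifold, with finitely many points removed, is a complete volume-minimizing immersed submanifold of $\R^6$ with finite total curvature. For $m\geq4$, every finitely presented group is the fundamental group of such a submanifold of $\R^{2m}$.

\subsection{Logarithmic singularities}

Let $L_F\subset\C^8$ and $L_T,L_S\subset\C^9$ be the germs of \cite[Theorem~1.2]{ChenLien}. Their rescalings approach the Harvey--Lawson cone in $C^1$ at the sharp rates $|\log r|^{-q}$, with $q=\frac12,1,\frac12$ respectively.

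\begin{corollary}\label{cor:log}
Each of $L_F,L_T,L_S$ agrees, to any prescribed order, with a vertex of a special Lagrangian of finite type in $\C^m$, and with a vertex of a closed special Lagrangian in $X$. These vertices have the same sharp logarithmic rates. The germs $L_T$ and $L_S$ occur on a single closed connected special Lagrangian in $X$.
\end{corollary}

Hence the power decay in Joyce's definition of a conical singularity \cite{JoyceI,JoyceV} can fail even for closed special Lagrangians in a flat Calabi--Yau manifold.

The idea of the proof is that a plane attached by a small Lawlor neck \cite{Lawlor} acts as a point charge. Attaching necks at points $p$ changes the linearized phase equation to
\begin{equation}\label{eq:intro}
 \Delta u=-\theta+\sum_p a_p\delta_p .
\end{equation}
A fine array of charges can cancel any small $\theta$. We prove that the admissible size of $\theta$ depends only on $m$, and not on $L$. A large angle can therefore be removed in finitely many steps.

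Cancelling an error by grafting many bubbles is an idea of Taubes \cite{Taubes}. Donaldson \cite{Donaldson} and Gournay \cite{Gournay} used it to prove Runge theorems for instantons and for pseudoholomorphic curves. The effect of a fine array of small holes on an elliptic equation goes back to Cioranescu and Murat \cite{CioranescuMurat}. For minimal surfaces, approximation by complete examples of finite total curvature is known through the Weierstrass representation \cite{AlarconLopez}, which has no counterpart here.

Gluing a fixed number of Lawlor necks was developed by Butscher \cite{Butscher}, Y.-I.~Lee \cite{YILee}, D.~Lee \cite{DLee} and Joyce \cite{JoyceV}. Pacini \cite{Pacini} used it to obtain special Lagrangians in $\C^m$ with arbitrarily many planar ends, and with singularities modelled on stable cones. Imagi \cite{Imagi} constructed compact examples with a $T^2$-cone singularity in almost Calabi--Yau manifolds. Dimler and Gaia \cite{DimlerGaia} realize arbitrary regular cones on special Lagrangians with boundary, and ask for global examples. Haskins and Pacini \cite{HaskinsPacini} applied the Lagrangian $h$-principle to special Lagrangian cones.

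Our submanifolds are immersed, and we do not prove that they can be embedded. We also obtain no useful bound on the number of ends.

\section*{AI Usage Statement}
This paper was written by Claude, an AI model. The arguments have not been checked by a human reader.

\section{The Lagrangian Phase Equation}\label{sec:phase}

\subsection{Graphs and weighted norms}

A \emph{scale} on $L$ is a positive function $\rho$ with two properties. First, each intrinsic ball $B(x,\rho(x))$ is relatively compact in $L$ and, after dilation by $\rho(x)^{-1}$, is a graph over $T_xL$ with small slope and uniformly bounded derivatives up to order ten. Second, $\rho$ varies by a uniformly bounded factor on these balls. A \emph{weight} is a positive function with the second property.

For a tensor $T$, let $|T|_{k,x}$ be its $C^{k,1/2}$ norm on $B(x,\rho(x))$, with derivatives of order $j$ multiplied by $\rho(x)^j$. Given weights $v,w$, let $\cF_w$ be the space of functions $f$, and $\cA_v$ the space of closed one-forms $\alpha$, for which
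\[
 \|f\|_w=\sup_x\frac{|f|_{0,x}}{w(x)},\qquad
 \|\alpha\|_v=\sup_x\frac{|\alpha|_{1,x}}{\rho(x)v(x)}
\]
are finite. On an immersion of finite type we use a scale comparable to $r$ on all ends, and the \emph{standard weights}
\[
 (v,w)=(r^\mu,r^\mu)\ \text{at vertices},\qquad
 (v,w)=(r^{-m},r^{-m-1/2})\ \text{on planar ends}.
\]
By increasing $\mu$, we assume that no cone at a vertex carries a homogeneous harmonic function of degree $2+\mu$.

Moser's argument, applied to the normal exponential map with the radial primitive along the fibers, gives a symplectic immersion of $\{|\xi|<c\rho\}\subset T^*L$ that extends $\iota$; see \cite[Section~4]{JoyceI} and \cite{Pacini}. Its fiber derivative along the zero section is $\xi\mapsto J\xi^\sharp$. The construction is local and commutes with dilations, so its bounds depend only on the constants of the scale. If $\alpha$ is closed and $\rho^{-1}|\alpha|_{1,x}$ is small, the image of its graph is Lagrangian, with angle
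\begin{equation}\label{eq:phase}
 \theta+\dv\alpha+Q(\alpha).
\end{equation}
The remainder depends pointwise on the $1$-jet of $\alpha$. It satisfies $Q(0)=0$ and
\begin{equation}\label{eq:Q}
 |Q(\alpha)-Q(\alpha')|_{0,x}\leq C\rho^{-2}
 \bigl(|\alpha|_{1,x}+|\alpha'|_{1,x}\bigr)|\alpha-\alpha'|_{1,x}.
\end{equation}
The same estimate holds for any smaller scale. We write $\Delta=\dv d$.

If the angle of the graph is a smooth function, then $\alpha$ is smooth by elliptic regularity. Where both angles are constant, Schauder estimates extend weighted bounds for $\alpha$ to all derivatives. In particular, if $\alpha\in\cA_v$ does not change the constant angle on an end, then a vertex remains a vertex with the same position and cone, and a planar end remains planar with the same asymptotic plane.

\subsection{Charges}

Let $g$ be the fundamental solution on $\R^m$, so that $\Delta g=\delta_0$ and $g$ is a multiple of $r^{2-m}$.

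\begin{lemma}\label{lem:charge}
On a planar end with constant angle, $\psi=ag+O(r^{1-m})$ for some $a\in\R$. If $\alpha\in\cA_v$ and $\dv\alpha\in\cF_w$, then on this end $\alpha=d(cg+u)$, where $c$ and $u$ depend linearly on $\alpha$ and
\[
 |c|+\sup r^{m-3/2}|u|_{2,x}\leq C\bigl(\|\alpha\|_v+\|\dv\alpha\|_w\bigr).
\]
\end{lemma}

\begin{proof}
The phase equation shows that the Euclidean Laplacian of $\psi$ is $O(r^{-3m})$. The end is simply connected, so $\alpha$ has a primitive of size $O(r^{2-m})$. Its Euclidean Laplacian is $O(r^{-m-1/2})$. Extend both functions to $\R^m$ by a cutoff. Each is then the Newton potential of its Laplacian. Expanding these potentials at infinity and applying Schauder estimates proves the lemma.
\end{proof}

We call $a$ the \emph{charge} of the end, and $c$ the charge of $\alpha$ on it. Dilation by $\eps$ multiplies $a$ by $\eps^m$. A special Lagrangian of finite type is \emph{unobstructed} if $\dv\colon\cA_v\to\cF_w$ has a bounded right inverse.

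\subsection{Lawlor necks}\label{sec:lawlor}

For special Lagrangian planes $\Pi,\Pi'$, write $\Pi\to\Pi'$ if, in complex coordinates given by an orthonormal basis of $\Pi$,
\[
 \Pi'=\operatorname{diag}(e^{i\phi_1},\dots,e^{i\phi_m})\Pi,\qquad
 \phi_j\in(0,\pi),\qquad \sum_j\phi_j=\pi .
\]
In this case, for each $a>0$ there is a special Lagrangian $S^{m-1}\times\R$ with two planar ends, asymptotic to $\Pi$ and $\Pi'$, with charges $a$ and $-a$ \cite{Lawlor}, \cite[Section~6]{JoyceV}. These necks differ by dilations. The \emph{symmetric neck}, with all $\phi_j=\pi/m$, is
\[
 \{\gamma y:\ y\in S^{m-1},\ \im\gamma^m=1,\ 0<\arg\gamma<\pi/m\}.
\]

Every Lawlor neck is unobstructed. Indeed, for $2-m<\nu<0$ the Laplacian is an isomorphism from the H\"older space with weight $r^\nu$ to the one with weight $r^{\nu-2}$ \cite{LockhartMcOwen,Marshall}. For forcing in $\cF_w$, the proof of Lemma~\ref{lem:charge} improves the decay of the solution to $r^{2-m}$. The same isomorphism gives a harmonic function tending to $0$ on one end and to $1$ on the other. Its Dirichlet integral is nonzero, so a multiple of its differential is a form
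\begin{equation}\label{eq:eta}
 \eta\in\cA_v,\qquad\dv\eta=0,\qquad\text{with charges $1$ and $-1$.}
\end{equation}

\section{Gluing with Uniform Constants}\label{sec:gluing}

We need a gluing theorem whose constants do not depend on the number of necks. Fix $\Lambda\geq1$ and a finite list of unobstructed special Lagrangians of finite type, called \emph{models}. For a parameter $\eps>0$, consider the following data in $\C^m$ or in a flat torus.

\begin{enumerate}
\item[(D1)] A graded Lagrangian immersion $Y$ with angle $\theta$, and a smooth function $\vartheta$ on $Y$. A scale $\rho_0$ and weights $v_0\leq1$, $w_0\geq v_0^2$ on $Y$, with constants bounded by $\Lambda$.
\item[(D2)] A finite set of marked points $p\in Y$, with disjoint balls $B_p=B(p,\ell)$, where $\Lambda^{-1}\leq\ell\leq\rho_0(p)/2$. On these balls $\rho_0,v_0,w_0\in[\Lambda^{-1},\Lambda]$ and $|d\vartheta|\leq\Lambda$. A smooth function $\phi\geq0$, possibly zero, with compact support outside the balls and $\|\phi\|_{w_0}\leq\Lambda$.
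\item[(D3)] Finitely many \emph{necks} $N_j$, each obtained from a model by a unitary map and a dilation with factor in $[\Lambda^{-1},\Lambda]$. The dilated neck $\eps N_j$ is centered at some point of the ambient space.
\item[(D4)] An injective assignment of a planar end of some $\eps N_j$ to each marked point $p$. The point $\iota(p)$ lies on the asymptotic plane of this end, within $\Lambda\eps$ of the center. This oriented plane is within angle $\Lambda\eps$ of $T_pY$, and $N_j$ is graded by the constant $\vartheta(p)$. Unassigned ends occur only in $\C^m$.
\end{enumerate}

Let $G_p$ be the Dirichlet Green function of $B_p$ with pole $p$, multiplied by a standard cutoff that equals one on $B(p,\ell/4)$ and zero outside $B(p,\ell/2)$. Then
\[
 \Delta G_p=\delta_p-\phi_p,\qquad \phi_p\in C_c^\infty(B_p),\qquad\int\phi_p=1 .
\]
Let $a_p$ be the charge of the end of $N_j$ assigned to $p$. If $N_j$ is a Lawlor neck, let $\eta_j$ be its form \eqref{eq:eta}; otherwise let $\eta_j=0$. Set $\Phi_j=\sum_pe_p\phi_p$, where $p$ runs over the points assigned to $N_j$ and $e_p$ is the charge of $\eta_j$ on the corresponding end. We make two hypotheses.

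\begin{enumerate}
\item[(H1)] There is a smooth closed form $\beta_0$ on $Y$, with $\rho_0^j|\nabla^j\beta_0|\leq\Lambda\rho_0v_0$ for $j\leq10$, such that
\[
 \theta+\eps^m\dv\beta_0=\vartheta+\eps^m\sum_pa_p\phi_p .
\]
\item[(H2)] There is a linear map $f\mapsto(\beta,c,(s_j))$ on $\cF_{w_0}$, with $\beta\in\cA_{v_0}$, such that
\[
 \dv\beta+c\phi=f+\sum_js_j\Phi_j,\qquad
 \|\beta\|_{v_0}+|c|+\sup_j|s_j|\leq\Lambda\|f\|_{w_0}.
\]
\end{enumerate}

Let $M$ be the manifold obtained by removing the marked points from $Y$ and attaching the assigned ends. In this section, constants $C$ and the rate at which terms $o(1)$ vanish as $\eps\to0$ depend only on $\Lambda$ and the models.

\begin{proposition}\label{prop:glue}
There is $\eps_0>0$, depending only on $\Lambda$ and the models, such that for $\eps\leq\eps_0$ the manifold $M$ has a graded Lagrangian immersion $\iota_M$ with the following properties.
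\begin{enumerate}
\item[(i)] Its angle is $\vartheta_M+c\phi$, where $c=o(1)$. The function $\vartheta_M$ equals $\vartheta$ outside the balls, is constant on the necks, and takes values in the convex hull of $\vartheta(Y)$.
\item[(ii)] Outside the balls, $|\iota_M-\iota_Y|_{1,x}\leq C\eps^m\rho_0v_0$.
\item[(iii)] After dilation by $\eps^{-1}$, each neck is the graph over $N_j$ of a closed form of standard norm $o(1)$. This holds on the part of $N_j$ left after cutting the assigned ends at a radius $R(\eps)\to\infty$.
\item[(iv)] Suppose $\vartheta=\phi=0$, and $Y\to\C^m$ has finite type with $\rho_0,v_0,w_0$ equivalent to the standard choices. Then $\iota_M$ is unobstructed.
\end{enumerate}
\end{proposition}

\begin{proof}
Identify $B_p$ with its orthogonal projection to the asymptotic plane of its end, and let $r$ be the distance from $\iota(p)$ in that plane. Fix $R_0$ so that all assigned ends are graphs over $\{r>\eps R_0/2\}$. Let $\chi$ be a cutoff equal to one on $[0,1]$ and zero on $[2,\infty)$.

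\smallskip
\emph{Step 1: the approximate solution.}
Put $\beta_1=\beta_0+\sum a_p\,dG_p$. By (H1), $\theta+\eps^m\dv\beta_1=\vartheta$ away from the marked points. Dilate by $\eps^{-1}$ about $\iota(p)$. On any fixed annulus $R\leq r/\eps\leq2R$, the graph of $\eps^m\beta_1$ over $Y$ converges with derivatives to the graph of $d(a_pg)$ over the plane. By Lemma~\ref{lem:charge}, the potential of the assigned end differs from $a_pg$ there by $O(R^{1-m})$.

Interpolate between the two potentials on this annulus, using $\eps N_j$ inside and the graph of $\eps^m\beta_1$ outside. Let $R=R(\eps)\to\infty$ so slowly that $R\eps$ and the error in the convergence above are at most $R^{-m-1}$. This defines a graded Lagrangian immersion $M_0$ of $M$. Define $\vartheta_M$ to be $\vartheta(p)$ on the neck, and to interpolate between $\vartheta(p)$ and $\vartheta$ by $\chi(r/R\eps)$.

Up to bounded factors, we give $M_0$ the scale and weights
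\[
 (\rho,v,w)=
 \begin{cases}
 (\eps\rho_{N_j},\ \eps^{-m}v_{N_j},\ \eps^{-m}w_{N_j})&\text{on the necks},\\
 (r,\ r^{-m},\ r^{1/2}+\eps^{1/2}r^{-m-1/2})&\text{on }B_p\cap\{r\geq\eps R_0\},\\
 (\rho_0,\ v_0,\ w_0)&\text{on the rest of }Y.
 \end{cases}
\]
Here $v_{N_j},w_{N_j}$ are the standard weights, and the first line applies to $N_j$ with its assigned ends removed. We have
\begin{equation}\label{eq:weights}
 \eps^mv\leq C,\qquad \eps^mv^2\leq Cw,\qquad
 \|\theta_{M_0}-\vartheta_M\|_w=o(\eps^m).
\end{equation}
To check the last estimate, note that the error vanishes inside the annuli. On the annuli it is $O(R^{-m-1})$, whereas $\eps^mw\geq C^{-1}R^{-m-1/2}$. Outside them it equals $Q(\eps^m\beta_1)=O(\eps^{2m}v^2)$. There the ratio $\eps^mv^2/w$ is $O((\eps/r)^{m-1/2})$ in $B_p$ and $O(\eps^m)$ elsewhere.

We also record two comparisons, valid in scale-invariant norms. Outside the regions $r<\eps R_0$, the metrics of $M_0$ and $Y$ differ by $O(\eps^mv)$. The metrics of $M_0$ and $\eps N_j$ agree for $r\leq R\eps$, and they differ by $o(1)$ wherever $r=o(1)$.

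\smallskip
\emph{Step 2: the right inverse.}
We show that $(\alpha,c)\mapsto\dv\alpha+c\phi$ has a right inverse $\cF_w\to\cA_v\times\R$ on $M_0$ with norm at most $C$. Let $\|f\|_w\leq1$, and put
\[
 r_1=\eps^{1/(2m+2)},\qquad r_2=r_1^{1/2}.
\]
The two terms of $w$ on $B_p$ are equal at $r=r_1$. Use $\chi(r/r_1)$ to write $f=f_0+\sum f_j$, where $f_j$ is supported on the $j$-th neck and in the adjacent regions $r\leq2r_1$. Then $f_j$ is bounded in the space with weight $\eps^{-m}w_{N_j}$ on $\eps N_j$. Since $|f_0|_{0,x}\leq Cr^{1/2}$ near $p$ and the H\"older exponent is $\frac12$, the extension of $f_0$ by zero is bounded in $\cF_{w_0}(Y)$.

As $N_j$ is unobstructed, we can solve $\dv\alpha_j=f_j$ on $\eps N_j$. By Lemma~\ref{lem:charge} and scaling, on the end assigned to $p$ we have
\begin{equation}\label{eq:neckform}
 \alpha_j=d(c_pg+u_p),\qquad |c_p|\leq C,\qquad |u_p|_{2,x}\leq C\eps^{1/2}r^{3/2-m}.
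\end{equation}
Apply (H2) to $f_0+\sum c_p\phi_p$, obtaining $\beta,c,s_j$. Add $s_j\eta_j$ to $\alpha_j$, with $\eta_j$ rescaled to have charges $\pm1$ on $\eps N_j$, and update $c_p$ and $u_p$. Then \eqref{eq:neckform} still holds, and
\begin{equation}\label{eq:base}
 \dv_Y\beta+c\phi=f_0+\sum_pc_p\phi_p .
\end{equation}
Write $\beta=db_p$ on $B_p$ with $b_p(p)=0$, and let $\zeta=1-\chi(r/\eps R_0)$. Define $\alpha=\alpha_j$ on the necks, $\alpha=\beta$ outside the balls, and
\[
 \alpha=d\Bigl(\chi(r/r_2)\,u_p+c_p\bigl(\zeta G_p+(1-\zeta)g\bigr)+\zeta b_p\Bigr)
 \quad\text{on }B_p\cap\{r\geq\eps R_0\}.
\]
These definitions match, so $\alpha$ is closed, and $\|\alpha\|_v\leq C$.

On the necks $\dv\alpha=f$. Outside the balls, $\dv\alpha+c\phi-f=O(\eps^mv_0^2)=o(w)$. In $B_p$ we treat the three terms in turn, writing $\Delta_N$ for the Laplacian of $\eps N_j$.

For the first term, $\Delta_Nu_p=f_j-c_p\Delta_Ng$. Changing the metric produces an error $o(1)\eps^{1/2}r^{-m-1/2}$. The cutoff produces an error of size $\eps^{1/2}r_2^{-m-1/2}=(r_1/r_2)^{m+1}r_2^{1/2}$ where $r\asymp r_2$. Both are $o(w)$, so
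\[
 \Delta\bigl(\chi(r/r_2)u_p\bigr)=f_j-c_p\chi(r/r_2)\Delta_Ng+o(w).
\]

For the second term, we claim that
\[
 \Delta\bigl(\zeta G_p+(1-\zeta)g\bigr)=\chi(r/r_2)\Delta_Ng-\phi_p+o(w).
\]
Fix $R'\geq2R_0$. For $r\geq R'\eps$, both $\Delta G_p+\phi_p$ and $\Delta_Ng$ are $O(\eps^mr^{-2m})$, and hence at most $C(R')^{1/2-m}w$. For $r\leq R'\eps$, the metric is that of the neck, $w\geq C(R')^{-1}\eps^{-m}$, and $\eps^{m-2}(G_p-g)$ tends to zero with derivatives in the dilated coordinates. The claim follows on letting $\eps\to0$ and then $R'\to\infty$.

For the third term, the cutoff produces an error $O(\eps^{-1})$ where $r\asymp\eps$, and the change of metric produces $O(\eps^mr^{-m-1})$. Hence
\[
 \Delta(\zeta b_p)=\dv_Y\beta+O(\eps^{m-1}w).
\]

Adding the three terms and using \eqref{eq:base} gives $\dv\alpha=f+o(w)$ in $B_p$. All of these estimates hold in the local H\"older norms, and each involves only one ball. Thus $\|\dv\alpha+c\phi-f\|_w=o(1)$, whatever the number of necks. The construction is linear in $f$, so a Neumann series gives the right inverse.

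\smallskip
\emph{Step 3: the nonlinear equation.}
By \eqref{eq:phase}, the graph of $\eps^m\alpha$ over $M_0$ has angle $\vartheta_M-\eps^mc\phi$ exactly when
\[
 \dv\alpha+c\phi=\eps^{-m}(\vartheta_M-\theta_{M_0})-\eps^{-m}Q(\eps^m\alpha).
\]
By \eqref{eq:Q} and \eqref{eq:weights}, the first term on the right has norm $o(1)$. The second has Lipschitz constant at most $C\sigma$ on the ball of radius $\sigma$ in $\cA_v$, for small $\sigma$. Step~2 and the contraction principle give a solution with $\|\alpha\|_v+|c|=o(1)$. This proves (i)--(iii), after renaming $c$.

In case (iv), the linearization at the solution differs by $o(1)$ from the operator of Step~2, so it has a bounded right inverse. Since the graph has constant angle and the neighborhood map is symplectic, this linearization is the divergence operator of $\iota_M$. The weights are equivalent to the standard ones, which proves (iv).
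\end{proof}

\section{Cancellation of the Phase}\label{sec:cancel}

In this section $L\to\C^m$ is a graded immersion of finite type with flat ends, and $\theta$ has compact support in $L$. Let $K\subset\bar L$ be a compact set that contains the vertices and is disjoint from $\supp\theta$. No component of $L$ lies in $K$, because $\C^m$ contains no closed special Lagrangian. We can therefore choose a compact smooth domain $U\subset L\setminus K$ that meets every component and contains $\supp\theta$ in its interior.

\subsection{The Poisson equation modulo $U$}

Write $V,W$ for the standard weights on $L$. The first lemma allows us to keep the vertices fixed, whatever their stability index.

\begin{lemma}\label{lem:macro}
There is a linear map $f\mapsto u$ on $\cF_W$ such that $\Delta u-f$ is supported in $U$ and
\[
 \|du\|_V+\|\Delta u-f\|_W\leq C_L\|f\|_W .
\]
\end{lemma}

\begin{proof}
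On the cone at a vertex, $\Delta$ is an isomorphism from the H\"older space with weight $r^{2+\mu}$ to the one with weight $r^\mu$, by the choice of $\mu$ \cite{LockhartMcOwen,Marshall}. The metric of $L$ converges to the cone metric, so $\Delta$ has a right inverse with these weights on a small neighborhood of the vertex. On a flat end we use the Newton potential, and on small balls the Dirichlet problem.

Patch finitely many such inverses $G_i$ by setting $\cG_0f=\sum\chi_i'G_i(\chi_if)$. Here $\{\chi_i\}$ is a partition of unity and $\chi_i'=1$ near $\supp\chi_i$. Then $\Delta\cG_0=I-\cE_0$, where $\cE_0$ is compact on $\cF_W$ and takes values in $C_c^\infty(L)$. The subspace
\[
 \operatorname{ran}(I-\cE_0)+\Delta C_c^\infty(L)+C_c^\infty(\operatorname{int}U)\subset\cF_W
\]
is closed, since its first summand is closed and has finite codimension.

Let $T$ be a continuous functional that annihilates this subspace. On $C_c^\infty(L)$ it is a harmonic distribution that vanishes in $U$, so it is zero there by unique continuation. Hence $T=T\circ\cE_0=0$. The subspace is therefore all of $\cF_W$, and a finite-rank correction of a parametrix for $I-\cE_0$ gives the required map.
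\end{proof}

\subsection{A fine array of charges}

Let $d_L$ be the signed distance to $\partial U$, negative in $U$. Choose $d_0>0$ so small that $\{d_L\leq4d_0\}$ is compact in $L$ and disjoint from $K$. We also require that, where $|d_L|\leq4d_0$, the function $d_L/d_0$ is smooth with universally bounded derivatives at scale $d_0$, and $|\Delta d_L|\leq1/(100d_0)$.

After decreasing $d_0$, we can choose a scale $\rho_L$ and normalize $V,W$ so that
\[
 V\leq1,\qquad V^2\leq W,\qquad
 \rho_L=d_0\ \text{ and }\ V=W=1\ \text{ on }\{d_L\leq4d_0\}.
\]
By taking $\rho_L$ to be a small multiple of $r$ on the ends, we arrange that the constants of the scale and the weights depend only on $m$.

For small $h>0$ let $Y=h^{-1}L$. On $Y$ put $d=d_L/h$, $D=d_0/h$ and
\[
 t=2+\min(d_+,D),\qquad
 \rho_0=\frac{t\rho_L}{10d_0},\qquad v_0=t^{-3/2}V,\qquad w_0=t^{-3}W .
\]
These satisfy (D1) with constants depending only on $m$. We continue to write $U$ for its dilation.

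For small $\ell>0$, choose a maximal set of points $z\in U$ at mutual distance at least $10\ell$. Let $p_+(z)$ and $p_-(z)$ lie at distance $2\ell$ from $z$, in opposite directions along a geodesic. These are the marked points. The balls $B_p$ are disjoint, and $\|\phi_p\|_{L^1}\leq C(m)$.

\begin{lemma}\label{lem:array}
There is $C_1=C_1(m)$ such that the following holds when $\ell$ is small in terms of $m$, and $h$ is sufficiently small.
\begin{enumerate}
\item[(i)] There is a linear map $f\mapsto(u,(s_z))$ on $\cF_{w_0}$ such that
\[
 \Delta u=f+\sum_zs_z\phi_{p_+(z)},\qquad
 |s_z|\leq C_1\ell^m\|f\|_{w_0},\qquad
 \|du\|_{v_0}\leq C(m,\ell)\|f\|_{w_0}.
\]
\item[(ii)] There is a function $u_0$ with $\|du_0\|_{v_0}\leq C(m,\ell)$ such that
\[
 \Delta u_0=\sum_pb_p\phi_p,\qquad |b_{p_\pm(z)}\mp\ell^m|\leq C_1\ell^{m+1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof $C$ depends only on $m$. Let $\|f\|_{w_0}\leq1$.

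We first move $f$ into $U$. Solve $\Delta u_1=f$ on the collar $\{-1<d<2D\}$ with zero boundary values. Since $|\Delta d|\leq1/(100D)$, the positive function $b=1-(3+d)^{-1/2}$ satisfies
\[
 -\Delta b\geq\tfrac12(3+d)^{-5/2}\geq C^{-1}|f|
\]
there. The maximum principle gives $|u_1|\leq C$. Schauder estimates then give $|u_1|_{2,x}\leq C$ for $-\frac12\leq d\leq\frac32D$.

Let $\zeta$ be a cutoff equal to one for $-\frac14\leq d\leq D$ and supported in $\{-\frac12<d<\frac32D\}$. Then $|d(\zeta u_1)|_{1,x}\leq C/t\leq C\rho_0v_0$, and
\[
 f-\Delta(\zeta u_1)=F_1+F_2 .
\]
Here $F_1$ is supported in $U$ and has norm at most $C$. The function $F_2$ is supported in $\{d\geq D\}$ and satisfies $|F_2|_{0,x}\leq CD^{-2}W$.

Regard $F_2$ as a function on $L$, apply Lemma~\ref{lem:macro}, and dilate the solution. This gives $u_2$ on $Y$ such that $\Delta u_2-F_2$ is supported in $U$ and has norm $O(h^2)$, and
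\[
 |du_2|_{1,x}\leq C_L\,h\rho_LV\leq C_L\,h^{1/2}\rho_0v_0 .
\]
The constant $C_L$ depends on $L$, but the factor $h^{1/2}$ absorbs it. For small $h$, the function $u_3=\zeta u_1+u_2$ therefore satisfies
\[
 \Delta u_3=f-F,\qquad \supp F\subset U,\qquad \|du_3\|_{v_0}+\|F\|_{w_0}\leq C .
\]

Next we replace $F$ by charges. Patch Dirichlet inverses on balls of radius $\frac12$ with bounded overlap, as in Lemma~\ref{lem:macro}. For functions $H$ supported in $\{d\leq1\}$ this gives
\[
 \Delta\cG H=H-\cE H,
\]
where $\cG\colon C^{0,1/2}\to C^{2,1/2}$ has norm at most $C$. Both $\cG$ and $\cE$ enlarge supports by at most $1$, and $\cE$ has a smooth kernel whose low-order derivatives are bounded by $C$.

Suppose that $H=\sum_zH_z$, where $H_z$ is supported in $B(z,10\ell)$, has integral zero, and has $L^1$ norm at most $C\ell^m$. Then each $\cE H_z$ has $C^1$ norm at most $C\ell^{m+1}$. At most $C\ell^{-m}$ of these functions are nonzero near any given point, so
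\begin{equation}\label{eq:dipole}
 \|\cE H\|_{w_0}\leq C\ell .
\end{equation}

Partition $U$ into Borel sets $U_z\subset B(z,10\ell)$, and put
\[
 s_z=-\int_{U_z}F,\qquad H=F+\sum_zs_z\phi_{p_+(z)} .
\]
Then $|s_z|\leq C\ell^m$, the estimate \eqref{eq:dipole} applies, and
\[
 \Delta(u_3+\cG H)=f+\sum_zs_z\phi_{p_+(z)}-\cE H .
\]
The error operator $f\mapsto\cE H$ has norm at most $C\ell\leq\frac12$. A Neumann series proves (i).

For (ii), let $H_0=\ell^m\sum_z(\phi_{p_+(z)}-\phi_{p_-(z)})$. By \eqref{eq:dipole}, $\|\cE H_0\|_{w_0}\leq C\ell$. Let $u_0$ be the sum of $\cG H_0$ and the solution given by (i) for $f=\cE H_0$.
\end{proof}

\subsection{Reducing the angle by a fixed amount}

\begin{proposition}\label{prop:step}
There is $\delta=\delta(m)>0$ with the following property. Let $\kappa\in[0,1]$ satisfy $(1-\kappa)\sup|\theta|\leq\delta$. Then there are graded immersions of finite type, on connected sums of $L$ with copies of $\R^m$ formed away from $K$, that converge to $L$ on $K$ to order $\mu$. Their angles vanish near $K$, are constant on each planar end, and are bounded in absolute value by $\kappa\sup|\theta|$. If $\kappa=0$, they are unobstructed.
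\end{proposition}

\begin{proof}
Fix $\ell=\ell(m)$ as in Lemma~\ref{lem:array}, with $C_1\ell\leq\frac14$. Let $\vartheta=\kappa\theta$ and $\phi=0$. We will choose $\eps=\eps(m)$ below, and we set $\delta=c_0\eps^m$ with $c_0=c_0(m)\leq1$ small.

The derivatives of $\theta$ on $Y$ tend to zero with $h$. Hence for small $h$ the function $f=\eps^{-m}(\vartheta-\theta)$ satisfies $C_1\|f\|_{w_0}\leq\frac14$. Let $u$ be the solution in Lemma~\ref{lem:array}(i), and put $\beta_0=d(u+u_0)$. Then
\[
 \theta+\eps^m\dv\beta_0=\vartheta+\eps^m\sum_pa_p\phi_p,\qquad
 \tfrac12\ell^m\leq|a_p|\leq\tfrac32\ell^m .
\]
Interior estimates bound the higher derivatives of $\beta_0$ as required in (H1). The function $u_0$ is included to keep the charges away from zero.

For each $p$ take a symmetric Lawlor neck, dilated so that one of its ends has charge $a_p$. Assign that end to $p$ and leave the other unassigned. Place the neck so that the assigned end is asymptotic to $e^{i(\vartheta(p)-\theta(p))/m}T_pY$. It then has angle $\vartheta(p)$, and the rotation is by at most $\delta\leq\eps$. Thus (D1)--(D4) and (H1) hold. Each $\Phi_j$ equals $\pm\phi_p$, so Lemma~\ref{lem:array}(i) gives (H2).

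The resulting constant $\Lambda$ depends only on $m$, and the only model is the symmetric neck. We can therefore take $\eps$ to be the constant $\eps_0$ of Proposition~\ref{prop:glue}, which depends only on $m$. Apply that proposition for each sufficiently small $h$, and dilate the result by $h$.

The statements about the angle and about unobstructedness follow from parts (i) and (iv). By (ii) and (iii), the immersion has finite type. Near $K$ we have $v_0\leq D^{-3/2}V$. Part (ii) and elliptic regularity therefore give convergence on $K$ to order $\mu$ as $h\to0$.
\end{proof}

\section{Proof of the Geometric Theorems}\label{sec:proofs}

\subsection{Complete special Lagrangians}

\begin{proof}[Proof of Theorem~\ref{thm:h}]
We enlarge $K$ to contain the vertices, and argue for all $L$ as in Section~\ref{sec:cancel}. Let $\Theta=\sup|\theta|$. If $\Theta\leq\delta$, we apply Proposition~\ref{prop:step} with $\kappa=0$ and are done.

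If $\Theta>\delta$, we apply it with $\kappa=1-\delta/\Theta$. The new immersion has $|\theta|\leq\Theta-\delta$, but its planar ends have constant angles $\theta_e$ that need not vanish. Cut off the potential of each end at a large radius. This makes the end flat and changes its angle by an arbitrarily small amount.

In unitary coordinates the end is now $\{e^sy:y\in S^{m-1},\ s\geq s_0\}$. Replace it by $\{e^{s+i\varphi(s)}y\}$, which is Lagrangian with angle
\[
 \theta_e+m\varphi+\arctan\varphi' .
\]
Let $\varphi$ pass slowly and monotonically from $0$ to $-\theta_e/m$, and then remain constant. The result again has flat ends and compactly supported angle, and it satisfies $|\theta|\leq\Theta-\delta/2$.

After at most $2\Theta/\delta$ such steps we reach the first case. Each step changes the immersion on $K$ by an arbitrarily small amount. This proves the theorem, and shows in addition that the special Lagrangians obtained are unobstructed.
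\end{proof}

We use the theorem of Gromov and Lees in the following form; see \cite{Gromov,Lees,EliashbergMishachev}, and \cite{HaskinsPacini} for the relative version. Let $\lambda$ be the Liouville form of $\C^m$, and let $Z$ be a compact $m$-manifold, possibly with boundary. Let $F\colon TZ\to\C^m$ map each fiber isomorphically onto a Lagrangian plane. Suppose that near $\partial Z$ we have $F=d\iota$ for an immersion $\iota$, and that $\iota^*\lambda$ extends to a closed form on $Z$. Then $\iota$ extends from a neighborhood of $\partial Z$ to a Lagrangian immersion of $Z$. Its differential is homotopic to $F$ through maps of the same kind, relative to that neighborhood.

If $Z$ is oriented and $F^*\Omega$ is positive, the homotopy provides a grading of the immersion that vanishes near $\partial Z$.

\begin{proof}[Proof of Theorem~\ref{thm:topology}]
Suppose that $TM\otimes\C$ is trivial, and choose a unitary trivialization $F$. After multiplying one component of $F$ by a function $M\to U(1)$, we may assume that $F^*\Omega$ is positive. The theorem of Gromov and Lees gives a graded immersion of $M$. Now apply Theorem~\ref{thm:h}. A connected sum with $\R^m$ replaces a ball by a punctured ball, so the compactification is still $M$.

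Conversely, take an immersion of finite type with compactification $M$, and make its ends flat by a cutoff. Replace each flat end by $\{\gamma(s)y:y\in S^{m-1}\}$. Here $\gamma$ is an immersed curve in $\C\setminus\{0\}$ that starts along the positive real axis and finally runs into $0$ along a ray. This closes the end with a Lagrangian disc. We obtain a Lagrangian immersion of $M$, so $TM\otimes\C$ is trivial.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:runge}(a)]
Choose a compact domain $P_0\subset\bar P$ with smooth boundary that contains $K$ and all the vertices in its interior. Form its double
\[
 \bar L=P_0\cup Z\cup P_0',\qquad Z=\partial P_0\times[0,\pi],
\]
where $P_0'$ is a copy of $P_0$ with the opposite orientation. Immerse $P_0$ by $\iota$ and $P_0'$ by $e^{-i\pi/m}\iota$. Both are special, and both extend slightly into $Z$.

Let $\nu$ be the outward normal of $\partial P_0$, and let $s$ be the coordinate on $[0,\pi]$. Define
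\[
 F(\xi)=e^{-is/m}d\iota(\xi)\quad(\xi\in T\partial P_0),\qquad
 F(\partial_s)=e^{is}e^{-is/m}d\iota(\nu).
\]
The images of $F$ are Lagrangian planes, and $F^*\Omega$ is positive. On $\partial Z$ the map $F$ agrees with the differentials of the two immersions, and after a small homotopy it does so near $\partial Z$.

The Liouville form has the same class in $H^1(\partial P_0;\R)$ at $s=0$ and at $s=\pi$, so it extends to a closed form on $Z$. The theorem of Gromov and Lees now gives a closed graded immersion of $L$ that is special on $P_0\cup P_0'$. Apply Theorem~\ref{thm:h} to $K$ together with the vertices.
\end{proof}

\subsection{Closed special Lagrangians}

\begin{proof}[Proof of Theorem~\ref{thm:runge}(b)]
Let $N$ be one of the unobstructed special Lagrangians from part (a). It suffices to approximate the projection of $N$ on compact subsets of $\bar N$, to order $\mu$. We will cap its ends with flat tori.

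\smallskip
\emph{Rational ends.}
Let $\mathbb K$ be the imaginary quadratic field containing $\Gamma$. The Cayley transform shows that matrices with entries in $\mathbb K$ are dense in $U(m)$. Dividing one column by the determinant gives the same statement for $SU(m)$. Hence the special Lagrangian planes that project to closed tori in $X$ are dense. We call these planes \emph{rational}.

Rotate each end of $N$ by an element of $SU(m)$ close to the identity, so that its direction becomes rational, and interpolate between potentials on a fixed annulus. The resulting angle is small and compactly supported. Since $N$ is unobstructed, \eqref{eq:Q} and the contraction principle remove it without changing the asymptotic planes. The new immersion is still unobstructed and is arbitrarily close to $N$ on compact sets. We may therefore assume that all ends of $N$ have rational directions $\Pi_1,\dots,\Pi_k$.

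\smallskip
\emph{The total charge.}
Let $a_e$ be the charge of the $e$-th end. We claim that $\sum a_e=0$. By Stokes' theorem, the integrals of a primitive of $\im\Omega$ over the spheres $\{r=R\}$ in the ends add up to zero; the vertices contribute nothing. Extend the potential $\psi_e$ smoothly over its plane. The $e$-th integral is then the integral of $\im\det(I+iD^2\psi_e)$ over a disc of radius $R$. This integrand is $\Delta\psi_e$ plus the divergence of a field of size $O(r^{1-3m})$. So the integral tends to $a_e$, which proves the claim.

It follows that there are numbers $A_e>0$, indexed modulo $k$, with
\begin{equation}\label{eq:kirchhoff}
 a_e+A_e-A_{e-1}=0 .
\end{equation}

\smallskip
\emph{Chains of tori.}
The relation $\Pi\to\Pi'$ of Section~\ref{sec:lawlor} is open among pairs of special Lagrangian planes. Ignoring orientations, every plane lies on the cycle
\[
 \Pi\to e^{i\pi/m}\Pi\to\dots\to e^{i\pi}\Pi=\Pi .
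\]
So any two nearby planes are joined by directed chains in both directions. Since $SU(m)/SO(m)$ is connected, the same holds for any two planes. Choose a directed chain from $\Pi_e$ to $\Pi_{e+1}$ for each $e$, with at least two intermediate planes. By openness we can take the intermediate planes to be rational.

Center $\eps N$ at $0\in X$. Let $T_e$ be the torus obtained by projecting the asymptotic plane of its $e$-th end. Assign that end to the projection of the point of this plane nearest the origin. Project a translate of each intermediate plane to a further torus. Let $Y$ be the disjoint union of all these special Lagrangian tori.

Consecutive tori in a chain are transverse, so they meet. Choose one intersection point for each such pair, and mark it on both tori. For generic translates, the marked points on each torus are distinct when $\eps=0$. They move by $O(\eps)$ as $\eps$ varies.

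At each chosen intersection in the $e$-th chain, place a Lawlor neck with charge $A_e$ on the earlier torus and $-A_e$ on the later one. The necks are these Lawlor necks and $N$ itself. Take $\vartheta=0$ and constant scale and weights on $Y$. Let $\phi\geq0$ have integral one and be supported away from the balls. Then (D1)--(D4) hold with $\Lambda$ independent of $\eps$.

By \eqref{eq:kirchhoff}, the charges on each torus add up to zero. Solving the Poisson equation on each torus gives (H1). For (H2), take $c=\int_Yf$. The Lawlor necks join the tori into a connected graph. Along a spanning tree we can therefore choose $s_j$, linearly in $f$, so that $f-c\phi+\sum s_j\Phi_j$ has integral zero on every torus. We then solve the Poisson equation again.

\smallskip
\emph{Conclusion.}
Proposition~\ref{prop:glue} gives a closed connected Lagrangian $M$ in $X$ with angle $c\phi$, where $c=o(1)$. It is obtained from $Y$ by a small perturbation and by modifications inside small balls, so it is homologous to $Y$. Hence
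\[
 \int_M\sin(c\phi)\,\mathrm{vol}_M=\int_M\im\Omega=\int_Y\im\Omega=0 .
\]
Since $\phi\geq0$ and $c$ is small, $c=0$. Thus $M$ is special.

Finally, take $\eps=1/n$ and compose the immersion with the covering map $z\mapsto nz$ of $X$. The result is again a closed special Lagrangian immersion. By Proposition~\ref{prop:glue}(iii) and elliptic regularity, it converges to the projection of $N$ on compact subsets of $\bar N$, to order $\mu$, as $n\to\infty$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:log}]
Each of the three germs has a regular tangent cone of multiplicity one, so it is a vertex after a constant rotation of the phase. Apply Theorem~\ref{thm:runge} to the germ, or to the disjoint union of $L_T$ and $L_S$. The new vertex differs from the old one by $O(r^{1+\mu})$, with derivatives. The normal graphs of their rescalings over the cone therefore differ by $O(r^\mu)$ in $C^1$. This is $o(|\log r|^{-q})$, so both the upper and the lower bound of \cite[Theorem~1.2]{ChenLien} persist.
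\end{proof}

\begin{thebibliography}{99}

\bibitem{AlarconLopez}
A.~Alarc\'on and F.~J. L\'opez,
\emph{Algebraic approximation and the Mittag-Leffler theorem for minimal surfaces},
Anal. PDE \textbf{15} (2022), 859--890.

\bibitem{Allard}
W.~K. Allard,
\emph{On the first variation of a varifold},
Ann. of Math. (2) \textbf{95} (1972), 417--491.

\bibitem{Butscher}
A.~Butscher,
\emph{Regularizing a singular special Lagrangian variety},
Comm. Anal. Geom. \textbf{12} (2004), 733--791.

\bibitem{ChenLien}
W.-C. Chen and C.-K. Lien,
\emph{Obstructed Harvey--Lawson cones and logarithmic special Lagrangian singularities},
preprint, 2026, arXiv:2611.30082.

\bibitem{CioranescuMurat}
D.~Cioranescu and F.~Murat,
\emph{A strange term coming from nowhere},
in Topics in the Mathematical Modelling of Composite Materials, Birkh\"auser, Boston, 1997, 45--93.

\bibitem{DimlerGaia}
B.~Dimler and F.~Gaia,
\emph{Special Lagrangians with multiple isolated singularities},
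preprint, 2026, arXiv:2607.26302.

\bibitem{Donaldson}
S.~K. Donaldson,
\emph{The approximation of instantons},
Geom. Funct. Anal. \textbf{3} (1993), 179--200.

\bibitem{EliashbergMishachev}
Y.~Eliashberg and N.~Mishachev,
\emph{Introduction to the $h$-Principle},
Graduate Studies in Mathematics \textbf{48}, Amer. Math. Soc., Providence, 2002.

\bibitem{Gournay}
A.~Gournay,
\emph{A Runge approximation theorem for pseudo-holomorphic maps},
Geom. Funct. Anal. \textbf{22} (2012), 311--351.

\bibitem{Gromov}
M.~Gromov,
\emph{Partial Differential Relations},
Springer, Berlin, 1986.

\bibitem{HarveyLawson}
R.~Harvey and H.~B. Lawson, Jr.,
\emph{Calibrated geometries},
Acta Math. \textbf{148} (1982), 47--157.

\bibitem{HaskinsPacini}
M.~Haskins and T.~Pacini,
\emph{Obstructions to special Lagrangian desingularizations and the Lagrangian prescribed boundary problem},
Geom. Topol. \textbf{10} (2006), 1453--1521.

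\bibitem{Imagi}
Y.~Imagi,
\emph{Example of compact special Lagrangians with a stable singularity},
preprint, 2016, arXiv:1601.02084.

\bibitem{JoyceI}
D.~Joyce,
\emph{Special Lagrangian submanifolds with isolated conical singularities. I. Regularity},
Ann. Global Anal. Geom. \textbf{25} (2004), 201--251.

\bibitem{JoyceV}
D.~Joyce,
\emph{Special Lagrangian submanifolds with isolated conical singularities. V. Survey and applications},
J. Differential Geom. \textbf{63} (2003), 279--347.

\bibitem{Lawlor}
G.~Lawlor,
\emph{The angle criterion},
Invent. Math. \textbf{95} (1989), 437--446.

\bibitem{DLee}
D.~A. Lee,
\emph{Connected sums of special Lagrangian submanifolds},
Comm. Anal. Geom. \textbf{12} (2004), 553--579.

\bibitem{YILee}
Y.-I. Lee,
\emph{Embedded special Lagrangian submanifolds in Calabi--Yau manifolds},
Comm. Anal. Geom. \textbf{11} (2003), 391--423.

\bibitem{Lees}
J.~A. Lees,
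\emph{On the classification of Lagrange immersions},
Duke Math. J. \textbf{43} (1976), 217--224.

\bibitem{LockhartMcOwen}
R.~B. Lockhart and R.~C. McOwen,
\emph{Elliptic differential operators on noncompact manifolds},
Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) \textbf{12} (1985), 409--447.

\bibitem{Marshall}
S.~P. Marshall,
\emph{Deformations of special Lagrangian submanifolds},
D.Phil. thesis, University of Oxford, 2002.

\bibitem{Pacini}
T.~Pacini,
\emph{Special Lagrangian conifolds, II: gluing constructions in $\C^m$},
Proc. Lond. Math. Soc. (3) \textbf{107} (2013), 225--266.

\bibitem{Simon}
L.~Simon,
\emph{Asymptotics for a class of non-linear evolution equations, with applications to geometric problems},
Ann. of Math. (2) \textbf{118} (1983), 525--571.

\bibitem{Taubes}
C.~H. Taubes,
\emph{The existence of anti-self-dual conformal structures},
J. Differential Geom. \textbf{36} (1992), 163--253.

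\end{thebibliography}
\end{document}
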